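\documentclass{article}
\usepackage{indentfirst}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\def\co{\colon\thinspace}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\s}{\mathfrak s}
\newcommand{\ba}{\boldsymbol\alpha}
\newcommand{\bb}{\boldsymbol\beta}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}

\begin{document}

\title{The classification of null-homologous Floer simple knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the null-homologous Floer simple knots in all closed oriented $3$--manifolds: up to connected sum with an unknot in another manifold, they are the Borromean knots. In particular, a null-homotopic Floer simple knot is always trivial. Ni proved this for irreducible manifolds with nonzero Thurston norm. Our main tool is a linear relation on the extremal knot Floer group, attached to an arc in a Seifert surface. The same tool proves Sivek's conjecture that the next-to-top term of knot Floer homology is at least as large as the top term.
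\end{abstract}

\section{Introduction}

A rationally null-homologous knot $K$ in a closed, connected, oriented $3$--manifold $Y$ gives a spectral sequence from $\HFK(Y,K)$ to $\HF(Y)$ \cite{OSzKnot,Ras}. The knot is {\it Floer simple} if
$$\dim\HFK(Y,K)=\dim\HF(Y).$$
Throughout, coefficients are in a fixed field $\F$, either $\mathbb Q$ or $\Z/2\Z$. The choice $\F=\mathbb Q$ gives the definition used in \cite{NiHier}.

The {\it Borromean knot} $B_g\subset\#^{2g}S^1\times S^2$ is the binding of the open book whose page has genus $g$ and one boundary component, and whose monodromy is the identity. Thus $B_0$ is the unknot in $S^3$. These knots are null-homologous and Floer simple \cite[Section~9]{OSzKnot}.

Ni \cite[Theorem~1.2]{NiHier} proved that a null-homotopic Floer simple knot is trivial, provided that $Y$ is irreducible and has nonzero Thurston norm. Chen \cite{Chen} recently extended this to rationally null-homologous knots in the same manifolds, answering a question of Ni. Neither theorem applies when the norm vanishes, as it does for rational homology spheres. Our main theorem has no hypothesis on $Y$.

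\begin{thm}\label{thm:Main}
A null-homologous knot $K\subset Y$ is Floer simple if and only if
$$(Y,K)\cong(\#^{2g}S^1\times S^2,B_g)\,\#\,(Y',U)$$
for some $g\ge0$ and some closed $3$--manifold $Y'$, where $U$ is the unknot.
\end{thm}

For $g>0$, the knot $B_g$ represents a nontrivial element of the free group $\pi_1(\#^{2g}S^1\times S^2)$, namely the boundary of the page. So we get the following.

\begin{cor}\label{cor:Trivial}
A Floer simple knot $K\subset Y$ is the unknot in each of these cases:

1) $K$ is null-homotopic, and $Y$ is arbitrary;

2) $K$ is null-homologous, and $Y$ has at most one $S^1\times S^2$ summand. This includes all irreducible manifolds and all rational homology spheres.
\end{cor}

The first step of the proof is a lower bound for the differentials that touch the extremal Alexander gradings. This bound also settles a conjecture of Sivek \cite[Conjecture~1.2]{BW}, and with it a question of Baldwin and Vela-Vick \cite{BV}. Both were open for knots in $S^3$.

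\begin{thm}\label{thm:NextTop}
Let $K\subset Y$ be a null-homologous knot with a minimal genus Seifert surface $F$ of genus $g\ge1$. Then
$$\dim\HFK(Y,K,[F],g-1)\ge\dim\HFK(Y,K,[F],g)>0.$$
\end{thm}

We also need the next result. For irreducible $Y$ it is essentially Chen's theorem. We must allow $Y$ to be reducible, so we give a separate short proof.

\begin{thm}\label{thm:Tori}
If a rationally null-homologous Floer simple knot has irreducible exterior $X$, then $H_2(X)$ is generated by embedded tori.
\end{thm}

The strategy for Theorem~\ref{thm:Main} is as follows. An arc in $F$ determines a subspace $L\subset H\oplus H$, where $H$ is the sutured Floer homology of the complement of $F$. If $K$ is Floer simple, then $L$ is the diagonal. Together with Theorem~\ref{thm:Tori}, this places each handle of $F$ in a submanifold of the form $\text{surface}\times S^1$. A Maslov index computation shows that the remaining planar part of $F$ is a fiber. Hence $K$ is fibered, and its monodromy turns out to be trivial.

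We do not classify the Floer simple knots that are only rationally null-homologous. These include the duals of all knots in $S^3$ with integral lens space surgeries. We also do not know the answer to the following question.

\begin{ques}
If a rational homology sphere contains a Floer simple knot with irreducible exterior, must it be an $L$--space?
\end{ques}

\subsection{Comparison with previous works}

Theorem~\ref{thm:Main} was known for $S^3$ \cite{OSzGenus}, for $L$--spaces \cite{NW}, for $\#^nS^1\times S^2$ \cite{NiAct}, for fibered knots \cite{HW}, and for irreducible manifolds with nonzero norm \cite{NiHier,Chen}. Eftekhary's preprint \cite{Ef} treats integer homology spheres. Li--Xie--Zhang \cite{LXZ} and Binns \cite{Binns} studied the analogous problem in sutured manifolds.

Theorem~\ref{thm:NextTop} was proved for fibered knots by Baldwin and Vela-Vick \cite{BV}. Further cases are due to Ni \cite{NiNext}, Binns--Wan \cite{BW} and Zhu \cite{Zhu}, among others. The Heegaard diagram in Section~\ref{Sect:Arc} comes from \cite{HKM,BV}. Binns and Wan used it for non-fibered knots, and proved Step~3 of Proposition~\ref{prop:Bound} under an extra hypothesis. The complex $C_F$ in that step is a counterpart of the extremal strands algebra of \cite{LOT}, and our maps $d_p,d_q$ are diagrammatic versions of bypass maps. The new point is that a single subspace $L$ controls the differentials in both $Y$ and $-Y$.

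The proof of Theorem~\ref{thm:Tori} follows the plan of \cite{NiHier} and uses Ni's form of Gabai's internal hierarchy. Like Chen, we carry a rank equality through regluings. Chen then applies Binns's theorem, while we show that the knot stays rationally null-homologous. The cut-and-paste argument in Lemma~\ref{lem:Fiber} is modeled on the proofs that Floer homology detects fibered knots \cite{Gh,NiFibred,Ju2}.

\subsection{Outline of the paper}

Section~\ref{Sect:Prelim} collects background. Theorem~\ref{thm:Tori} is proved in Section~\ref{Sect:Closed}. In Section~\ref{Sect:Arc} we construct the relation $L$ and prove Theorem~\ref{thm:NextTop}. In Section~\ref{Sect:Handles} we split off the handles of $F$. Section~\ref{Sect:Proof} treats the planar part and completes the proof of Theorem~\ref{thm:Main}.

\section{Floer homology and the Thurston norm}\label{Sect:Prelim}

We write $X$ for the exterior of $K$ and $\|\cdot\|$ for the Thurston norm, and we identify $H_2(M,\partial M)$ with $H^1(M)$. Holomorphic curves are counted in the cylindrical setting \cite{Lip}. When $\F=\mathbb Q$, we fix the coherent orientation for $Y$ and give the other diagrams orientations compatible with it. The results quoted below hold for any such choice, and no argument depends on the resulting signs.

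\begin{thm}\label{thm:Adj}
1) Let $G$ be a closed connected surface of positive genus in $Y$, in $X$, or in a balanced sutured manifold. If the corresponding group $\HF$, $\HFK$ or $SFH$, possibly with local coefficients, is nonzero in the Spin$^c$ structure $\s$, then $|\langle c_1(\s),[G]\rangle|\le-\chi(G)$.

2) $\HF(Y)\ne0$. If $K$ is rationally null-homologous and $X$ is irreducible with incompressible boundary, then for each $h\in H_2(X)$ there is an $\s$ with $\HFK(Y,K,\s)\ne0$ and $\langle c_1(\s),h\rangle=-\|h\|_X$.
\end{thm}

Part 1) is the adjunction inequality \cite[Theorem~7.1]{OSzAnn2}, whose proof is the same in all these settings. For 2), see \cite[Section~2]{NiCos} and \cite[Proposition~6.6]{NiHier}.

The {\it support} of a balanced sutured manifold is the set of $\s$ with $SFH(M,\gamma,\s)\ne0$. A Spin$^c$ structure is {\it outer} for a decomposing surface $R$ if it is represented by a unit vector field that nowhere equals the negative unit normal of $R$.

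\begin{thm}[Juh\'asz \cite{Ju1,Ju2,Ju3}]\label{thm:Juhasz}
1) $SFH$ is nonzero for taut balanced sutured manifolds, and one-dimensional for products.

2) Let $(M,\gamma)\stackrel{R}{\rightsquigarrow}(M',\gamma')$ be a decomposition of a balanced sutured manifold. Suppose that $R$ has no closed components, and that in each component of $R(\gamma)$ the closed curves of $\partial R$ are parallel, coherently oriented and homologically nontrivial. Then $SFH(M',\gamma')$ is the sum of the groups $SFH(M,\gamma,\s)$ with $\s$ outer. The isomorphism respects the extension map on Spin$^c$ structures, which is affine over $H_1(M')\to H_1(M)$. If this sum is nonzero, the outer elements of the support form its extreme face in the direction given by $[R]$.

3) If $F$ is a minimal genus Seifert surface of genus $g$ and $N$ is the complementary sutured manifold, then $\HFK(Y,K,[F],\pm g)\cong SFH(N)\ne0$, and $\HFK(Y,K,[F],i)=0$ for $|i|>g$.
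\end{thm}

For $\psi\in H^1(M)$, let $\mathrm{wd}(\psi)$ be the maximum of $\psi(\s-\s')$ over $\s,\s'$ in the support. Here $\s-\s'$ is viewed in $H_1(M)$.

\begin{prop}\label{prop:Width}
Let $M$ be irreducible, with boundary consisting of incompressible tori $T_j$ and with $H_2(M)$ generated by tori. Put two sutures of slope $\mu_j$ on each $T_j$. If $\psi(\mu_j)>0$ for all $j$, then $\mathrm{wd}(\psi)=\|\psi\|+\sum_j\psi(\mu_j)$.
\end{prop}
\begin{proof}
This is a case of \cite[Proposition~7.7]{FJR}. We recall why it holds over $\F$. Take a norm minimizing surface dual to $\psi$ with coherently oriented boundary. Its closed components are tori, so by Theorem~\ref{thm:Adj} they contribute to neither side. The remaining surface gives a taut decomposition with either orientation. By Theorem~\ref{thm:Juhasz}, both extreme values computed in \cite[Lemma~3.10]{Ju2} are attained, and this gives the formula.
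\end{proof}

\begin{lem}\label{lem:Cut}
Let $(S,\ba,\bb)$ be an admissible diagram of a balanced sutured manifold. Let $\delta\subset S-\ba-\bb$ be a simple closed curve whose images in $R_+$ and $R_-$ are homologically nontrivial. Then cutting $S$ along $\delta$ does not change the dimension of $SFH$.
\end{lem}
\begin{proof}
The gradient flow lines through $\delta$ form a product annulus, and the cut diagram represents the decomposition along it. The vector field associated with any generator is tangent to this annulus, so its Spin$^c$ structure is outer. Now apply Theorem~\ref{thm:Juhasz}.
\end{proof}

\begin{lem}\label{lem:Replace}
Let $M$ be irreducible, and let $V\subset\mathrm{int}(M)$ be a compact submanifold bounded by incompressible tori. Let $G$ be a closed incompressible surface that meets $\partial V$ in curves essential in both surfaces. If $[G]$ comes from $H_2(M-V)$, then there is a closed surface $G'\subset M-V$ such that $[G']-[G]$ is a combination of components of $\partial V$ and
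$$\chi_-(G')=\chi_-(G)-\chi_-(G\cap V).$$
\end{lem}
\begin{proof}
The class of $G\cap V$ in $H_2(V,\partial V)$ is zero. So the curves of $G\cap\partial V$ can be paired off by nested annuli parallel to $\partial V$. Replace $G\cap V$ with these annuli. No piece is a disk, so no sphere is created.
\end{proof}

\section{Closed surfaces in the exterior}\label{Sect:Closed}

In this section $K\subset Y$ may be any oriented knot. Take a doubly pointed diagram which is weakly admissible for both $w$ and $z$. Counting disks with $n_w=0$ and weight $t^{n_z}$ gives a free complex over $\F[t]$, which splits according to $\s_w(\x)$. Let $k(\s)$ be the dimension of the homology of the $\s$--summand at $t=0$, and let $f(\s)$ be its dimension over $\F(t)$. Then
$$k(\s)\ge f(\s).$$
Here $k(\s)=\dim\HFK(Y,K,\s)$, and $f(\s)$ is the dimension of $\HF(Y,\s)$ with the local coefficients defined by $[K]$. If $K$ is rationally null-homologous, this local system is trivial, and $K$ is Floer simple exactly when $k=f$.

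\begin{defn}
For a closed connected surface $G\subset X$ of genus $>1$, let $\mathfrak S(G)$ be the set of $\s$ with $\langle c_1(\s),[G]\rangle=\chi(G)$. We call $G$ {\it simple} if $k$ and $f$ agree on $\mathfrak S(G)$ and are not identically zero there.
\end{defn}

By adjunction, a simple surface is norm minimizing in $X$.

\begin{lem}\label{lem:Reglue}
A simple surface $G$ remains simple if $(Y,K)$ is cut along $G$ and reglued.
\end{lem}
\begin{proof}
Since $k\ge f$, it suffices to show that the sums of $k$ and of $f$ over $\mathfrak S(G)$ are unchanged. We argue as for \cite[Proposition~6.8]{NiHier}. It is enough to treat one Dehn twist along a non-separating curve in $G$. This curve misses $K$, so its surgery exact triangle holds both at $t=0$ and over $\F(t)$. The maps preserve the evaluation of $c_1$ on a parallel copy of $G$. In the third manifold, $G$ compresses in the complement of $K$ to a surface of genus $g(G)-1$. So the relevant summand of the third term vanishes by adjunction.
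\end{proof}

\begin{lem}\label{lem:Torsion}
If $X$ contains a simple surface $G$, then $K$ is rationally null-homologous.
\end{lem}
\begin{proof}
Exchanging $w$ and $z$ gives functions $k'\ge f'$. The substitution $t\mapsto t^{-1}$ shows that $f'=f$. Since $\s_z-\s_w=\pm\mathrm{PD}[K]$, we have $k'(\s)=k(\s+\eta)$ with $\eta=\pm\mathrm{PD}[K]$. The set $\mathfrak S(G)$ is invariant under translation by $\eta$, because $K$ misses $G$. On this set,
$$k(\s+\eta)\ge f(\s)=k(\s).$$
So for some $\s$ we have $k(\s+n\eta)>0$ for all $n\ge0$. As $k$ has finite support, $\eta$ is torsion.
\end{proof}

Let $W$ be the exterior of the figure-eight knot. Form the closed manifold $Z=X\cup W$ by gluing the Seifert longitude of $W$ to the meridian of $K$.

\begin{lem}\label{lem:W}
Suppose that $K$ is rationally null-homologous and that $X$ is irreducible with incompressible boundary. Then $Z$ is irreducible, and $H_2(X)\to H_2(Z)$ is an isomorphism preserving the Thurston norm. Every taut surface in $Z$ is isotopic into $X$.
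\end{lem}
\begin{proof}
The torus $\partial W$ is incompressible on both sides, so $Z$ is irreducible. The meridian has infinite order in $H_1(X)$, so the Mayer--Vietoris sequence gives the isomorphism. Isotope a taut surface $G$ to meet $\partial W$ minimally. By Lemma~\ref{lem:Replace}, $\chi_-(G\cap W)=0$. No component of $G$ lies in $W$, since $H_2(W)=0$. So $G\cap W$ consists of incompressible annuli. These are boundary parallel because $W$ is hyperbolic, and minimality gives $G\cap W=\emptyset$.
\end{proof}

For $h\in H_2(Z)$, let $\mathcal B_Z(h)$ be the set of classes $c_1(\s)$ with $HF^+(Z,\s)\ne0$ and $\langle c_1(\s),h\rangle=-\|h\|$. This set is nonempty, and $\mathcal B_Z(mh+h')\subset\mathcal B_Z(h)$ for large $m$ \cite[Theorem~6.1, Lemma~3.3]{NiHier}.

\begin{thm}[{\cite[Theorem~3.5]{NiHier}}]\label{thm:Hier}
Let $G$ be a connected taut surface of genus $>1$ in a closed irreducible manifold $Z$. There are pairs $(Z,G)=(Z_0,G_0),\dots,(Z_n,G_n)$, with $G_i$ connected and taut in $Z_i$, such that $Z_{i+1}$ is obtained by cutting $Z_i$ along $G_i$ and regluing,
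$$\mathcal B_{Z_{i+1}}([G_{i+1}])\subset\mathcal B_{Z_{i+1}}([G_i]),$$
and $Z_n=G_n\times S^1$ with fiber $G_n$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:Tori}]
We may assume that $\partial X$ is incompressible, since otherwise $X$ is a solid torus. If the theorem fails, then $X$ contains a connected norm minimizing closed surface $G$ of genus $>1$. It is simple by Theorem~\ref{thm:Adj}, and taut in $Z$ by Lemma~\ref{lem:W}. Apply Theorem~\ref{thm:Hier}.

We claim that, after an isotopy, $Z_i=X_i\cup W$ and $G_i$ is a simple surface in $X_i$. Here $X_i$ is the exterior of a knot $K_i\subset Y_i$, and is irreducible with incompressible boundary. The claim for $i=n$ is a contradiction, because $G_n\times I$ contains no incompressible torus.

Assume the claim for $i$. Regluing $X_i$ along the incompressible surface $G_i$ gives $X_{i+1}$, which is again irreducible with incompressible boundary. By Lemmas~\ref{lem:Reglue} and~\ref{lem:Torsion}, $G_i$ is simple in $X_{i+1}$ and $K_{i+1}$ is rationally null-homologous. So Lemma~\ref{lem:W} lets us move $G_{i+1}$ into $X_{i+1}$.

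Put $a=[G_{i+1}]$ and $b=[G_i]$. For large $m$, an element of $\mathcal B_{Z_{i+1}}(ma-b)$ lies in both $\mathcal B_{Z_{i+1}}(a)$ and $\mathcal B_{Z_{i+1}}(b)$. Therefore
$$\|ma-b\|=m\|a\|-\|b\|.$$
As $\|b\|>0$, the genus of $G_{i+1}$ is greater than $1$. Let $\s\in\mathfrak S(G_{i+1})$ satisfy $k(\s)\ne0$. Adjunction for $ma-b$ gives $\langle c_1(\s),b\rangle\le-\|b\|$, and adjunction for $b$ gives equality. So $\s\in\mathfrak S(G_i)$, and $k(\s)=f(\s)$. Such an $\s$ exists by Theorem~\ref{thm:Adj}. Hence $G_{i+1}$ is simple.
\end{proof}

\section{The relation attached to an arc}\label{Sect:Arc}

\subsection{Arc pairs}

Call a crossing in a Heegaard diagram a {\it sink} if two opposite quadrants lie in blocked regions, and the other two are the quadrants that a bigon ending at the crossing can cover. A region is blocked if it meets the boundary or contains $z$. Define a {\it source} in the same way, using bigons that start at the crossing.

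\begin{construction}\label{constr:Pair}
Let $(S,\ba,\bb)$ be an admissible diagram of a balanced sutured manifold $M$, with complex $C$ and homology $H$. An {\it arc pair} consists of transverse proper arcs $a\subset S-\ba$ and $b\subset S-\bb$, each with one end in each of two short intervals $p,q\subset\partial S$.

Attach a band to $S$ along $p$ and $q$. Close up $a$ to a new $\alpha$--curve and $b$ to a new $\beta$--curve, so that they cross three times in the band, at $v_p,v_0,v_q$ in this order. We always order the ends of $a$ and $b$ so that $v_p,v_q$ are sinks and $v_0$ is a source. Between the two curves, the band consists of a triangle at $p$, two bigons, and a triangle at $q$. The rest of the band is blocked.

A periodic domain involving the new curves takes both signs in the band, so the new diagram is admissible. Let $D$ be its complex, and let $E$ be the span of the generators contained in $S$. Comparing multiplicities at the three crossings, we find that for $x\in C$ and $y\in E$,
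\begin{align*}
\partial(xv_p)&=(\partial x)v_p,&\partial(xv_0)&=-(\partial x)v_0+xv_p-xv_q,\\
\partial(xv_q)&=(\partial x)v_q,&\partial y&=\partial_Ey+d_p(y)v_p+d_q(y)v_q.
\end{align*}
Here $\partial_E$ counts curves missing the band. The map $d_p$ counts curves that cover the triangle at $p$ once and miss the rest of the band, and $d_q$ is similar. The signs are fixed by using the two bigons to identify the three copies of $C$. Up to sign, $d_p$ and $d_q$ are chain maps. Define
$$L=\{(d_py,-d_qy)\mid y\in H_*(E)\}\subset H\oplus H,$$
and let $\Delta\subset H\oplus H$ be the diagonal.
\end{construction}

Let $\iota\co C\to D$ be the map $x\mapsto xv_p$, and let $\pi\co D\to C$ take the coefficient of $v_0$.

\begin{lem}\label{lem:Linear}
We have $\dim\ker\iota_*=\dim L-\dim(L\cap\Delta)$ and $\dim\mathrm{im}\,\pi_*=\dim(L\cap\Delta)$.
\end{lem}
\begin{proof}
Cancelling $Cv_0$ against $Cv_q$ turns $D$ into the cone of $d_p+d_q$. So $\ker\iota_*=\{x-x'\mid(x,x')\in L\}$. A class $x$ is in the image of $\pi_*$ if and only if some $y\in H_*(E)$ has $d_py=-x$ and $d_qy=x$. This says that $(x,x)\in L$.
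\end{proof}

Let $\varepsilon\in H_1(M)=H_1(S)/\langle\ba,\bb\rangle$ be the class of the loop formed by $a$ and $b$.

\begin{lem}\label{lem:Graded}
For one orientation of this loop, $E$ splits into subcomplexes $E_\s$ with $d_p(E_\s)\subset C_\s$ and $d_q(E_\s)\subset C_{\s+\varepsilon}$.
\end{lem}
\begin{proof}
Given a generator $\y$ of $E$, let $\s$ be the Spin$^c$ structure whose generators $\x$ are joined to $\y$ through $p$. That is, form the usual $1$--cycle from $\alpha$--paths and $\beta$--paths between $\y$ and $\x$, let the paths on $a$ and $b$ end at $p$, and require this cycle to vanish in $H_1(M)$. Ending the paths at $q$ instead changes the cycle by $\pm\varepsilon$.
\end{proof}

\subsection{Comparison with the knot filtration}

Let $K$ be null-homologous, let $F$ be a minimal genus Seifert surface of genus $g\ge1$, and let $N$ be the complementary sutured manifold. Both $R_\pm(N)$ are identified with $F$. Take any admissible diagram $(S,\ba,\bb)$ of $N$. A {\it lift} of an arc $\tau\subset F$ is an arc pair such that $a$ represents $\tau$ in $R_-(N)$ and $b$ represents $\tau$ in $R_+(N)$, up to moving the ends within $p$ and $q$.

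Write $\HFK(i)$ for $\HFK(Y,K,[F],i)$, and let $d^1\co\HFK(i)\to\HFK(i-1)$ be the first differential of the spectral sequence. Let $\rho_+$ be its rank for $i=g$ and $\rho_-$ its rank for $i=1-g$. By the symmetries of knot Floer homology \cite{OSzKnot}, these numbers do not depend on the orientation of $K$, and they are exchanged when $Y$ is replaced with $-Y$.

\begin{prop}\label{prop:Bound}
For any lift of a non-separating arc $\tau\subset F$,
$$\rho_-\ge\dim L-\dim(L\cap\Delta),\qquad\rho_+\ge\dim H-\dim(L\cap\Delta).$$
\end{prop}
\begin{proof}
By Lemma~\ref{lem:Linear}, we must show that $\dim\ker\iota_*\le\rho_-$ and $\dim\mathrm{coker}\,\pi_*\le\rho_+$. Absorb into $S$ all of the band except a short piece around $v_p$. This does not change $C$, $D$ or $\iota$, and the band now contains a single crossing, which is a sink. We can do the same around $v_0$ and then reverse the orientation of the surface. This replaces $Y$ with $-Y$, makes $v_0$ a sink, and turns $\pi$ into the dual inclusion. So it suffices to prove $\dim\ker\iota_*\le\rho_-$ for a band with a single sink.

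\smallskip\noindent{\bf Step 1: a diagram for $K$.}
Extend $\tau=\tau_1$ to disjoint arcs $\tau_1,\dots,\tau_{2g}$ cutting $F$ into a disk. Obtain $\tau_i'$ from $\tau_i$ by pushing both ends slightly along $\partial F$, so that $\tau_i\cap\tau_i'$ is one point $\theta_i$. Put $z$ in the large region of $F$. Choose the direction of pushing so that every $\theta_i$ is a sink, and call it forward.

Let $\Sigma=S\cup F$, with the band identified with a neighborhood of $\tau_1$. Close up $\tau_i$ and $\tau_i'$ to curves $\alpha_i$ and $\beta_i$, using disjoint lifts in $S$ and the given lift for $i=1$. Together with $\ba$ and $\bb$, these form a Heegaard diagram of $Y$ in which $K=\partial F$ lies on $\Sigma$. It is weakly admissible, since a periodic domain involving $\alpha_i$ or $\beta_i$ takes both signs near $\theta_i$.

Put $z$ on $K$. Going forward from $z$, number the $\alpha$--strands crossing $K$ from $1$ to $4g$, and likewise the $\beta$--strands. By finger moves in a collar of $K$, drag the $\beta$--strands forward, keeping their order, until they all cross $K$ after the last $\alpha$--strand and before $z$. Put $w$ on $K$ between the last $\alpha$--strand and the first $\beta$--strand. This is a doubly pointed diagram for $K$.

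\smallskip\noindent{\bf Step 2: the Alexander grading.}
Inside $F$, the $k$th $\beta$--strand now crosses the $l$th $\alpha$--strand once for each $k<l$. Call this crossing $(k,l)$. For a domain and $0\le k\le l\le4g$, let $n_{kl}$ be its multiplicity in the part of the collar in $F$ that lies between $\beta$--strands $k$ and $k+1$ and between $\alpha$--strands $l$ and $l+1$. Strands numbered $0$ or $4g+1$ impose no condition. Then $n_{kk}=n_z$ and $n_{0,4g}=n_w$. The other regions meeting $K$ have multiplicities $n_{0m}$ and $n_{m,4g}$, for $0<m<4g$.

If the domain goes from $\x$ to $\y$, then
\begin{equation}\label{eq:Corner}
[(k,l)\in\y]-[(k,l)\in\x]=n_{k-1,l}+n_{k,l-1}-n_{k-1,l-1}-n_{kl},
\end{equation}
where a bracket is $1$ if the statement in it holds and $0$ otherwise. The sign is correct because the quadrant $n_{k-1,l}$ has the same orientation type as the thin quadrants at a sink $\theta_i$. Adding these equations and the similar ones at the $\theta_i$ gives
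$$|\y\cap F|-|\x\cap F|=n_w-n_z.$$
So the number of coordinates outside $F$ defines the knot filtration on the complex with $z$ blocked. Up to a constant it is the Alexander grading with respect to $[F]$, also across different Spin$^c$ structures, since the $1$--cycle joining $\x$ to $\y$ has intersection number $\pm(|\y\cap F|-|\x\cap F|)$ with $F$. Let $\mathcal F_0\subset\mathcal F_1$ be the subcomplexes spanned by the generators with at least $2g$ and at least $2g-1$ coordinates in $F$.

\smallskip\noindent{\bf Step 3: the lowest level.}
Let $\theta=\{\theta_1,\dots,\theta_{2g}\}$. Since the $\theta_i$ are sinks, $\x\mapsto\x\cup\theta$ is a chain map $C\to\mathcal F_0$. We show that it is a quasi-isomorphism.

For $0<m<4g$, let $\lambda_m(\x)$ be the number of coordinates $(k,l)$ of $\x$ with $k\le m<l$. Summing (\ref{eq:Corner}) over this rectangle gives
$$\lambda_m(\y)-\lambda_m(\x)=n_w+n_z-n_{0m}-n_{m,4g}.$$
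The domains counted in $\mathcal F_0$ have $n_w=n_z=0$. So $\lambda=\sum_m\lambda_m$ is a filtration on $\mathcal F_0$, and the associated graded differential counts exactly the curves missing $K$. The associated graded complex is therefore $C\otimes C_F$, where $C_F$ is defined by the arcs in $F$ with $\partial F$ blocked. The only generator of $C_F$ with $\lambda=0$ is $\theta$. It remains to prove that $\dim H_*(C_F)=1$, for then the part with $\lambda>0$ is acyclic.

Attach a separate band to $F$ for each of the $4g$ arcs, and close up the arc through it. This gives a sutured diagram with complex $C_F$. In the corresponding sutured manifold $M'$, each $2$--handle cancels its band, so $M'$ is the handlebody $F\times I$. The surface $R_-(M')$ consists of the disk $F-\bigcup\tau_i$ and the $\beta$--bands, which are all attached along one interval of $\partial F$. In $M'$ the cores of these bands are homotopic to the $\beta$--arcs. Closed up in that interval, the $\beta$--arcs form a free basis of $\pi_1(F)$. Thus $\pi_1(R_-(M'))\to\pi_1(M')$ is an isomorphism, and $M'$ is a product by \cite[Theorem~10.2]{Hempel}. Hence $\dim H_*(C_F)=1$.

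In particular $H_*(\mathcal F_0)=H\ne0$. By Theorem~\ref{thm:Juhasz}, $\mathcal F_0$ is the level $-g$ of the filtration.

\smallskip\noindent{\bf Step 4: the kernel of $\iota_*$.}
The generators containing $\theta_2,\dots,\theta_{2g}$ span a subcomplex $D'\subset\mathcal F_1$ that contains $C$. A domain counted in $D'$ vanishes near these sinks, so it has no boundary on $\alpha_i$ or $\beta_i$ for $i\ge2$. Erase those curves and undo the finger moves of $\beta_1$. We recover the diagram defining $D$, with the rest of $F$ absorbed into the region containing $z$.

This isotopy misses $z$ and the sink $\theta_1$, so it induces a quasi-isomorphism $D'\to D$ which is the identity on $C$. Hence $\ker\iota_*$ lies in the kernel of $H_*(\mathcal F_0)\to H_*(\mathcal F_1)$. That kernel is the image of $d^1$, and has dimension $\rho_-$.
\end{proof}

\begin{cor}\label{cor:Diag}
If $K$ is Floer simple, then $L=\Delta$ for every lift of every non-separating arc in $F$.
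\end{cor}

\subsection{The next-to-top term}

\begin{proof}[Proof of Theorem~\ref{thm:NextTop}]
Choose a lift of a non-separating arc $\tau$, and mark a point in the triangle at $q$. Work over $\Lambda=\F(t)$, weighting each curve by $t$ to the power of its multiplicity at the marked point. This replaces $d_q$ with $td_q$, and $L$ with
$$L_t=\{(x,tx')\mid(x,x')\in L\otimes\Lambda\}.$$
In both closed diagrams used for Proposition~\ref{prop:Bound}, we get the local system defined, up to sign, by a loop in $F$ dual to $\tau_1$. That proof is unchanged. So the twisted ranks satisfy
$$\rho_++\rho_-\ge\dim H+\dim L-2\dim(L_t\cap\Delta).$$
The subspaces $\{x=tx'\}$ and $\{x=t^{-1}x'\}$ of $L\otimes\Lambda$ meet trivially. They have the same dimension, as $L$ is defined over $\F$. The first is isomorphic to $L_t\cap\Delta$. Hence $2\dim(L_t\cap\Delta)\le\dim L$, and $\rho_++\rho_-\ge\dim H$.

Let $\bar d^1$ be the differential obtained from $d^1$ by exchanging the basepoints. It raises the Alexander grading by one. By symmetry, in the sequence
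$$\HFK(g;\Lambda)\stackrel{d^1}{\longrightarrow}\HFK(g-1;\Lambda)\stackrel{\bar d^1}{\longrightarrow}\HFK(g;\Lambda)$$
the two maps have ranks $\rho_+$ and $\rho_-$. The terms of $\partial^2=0$ with $n_w=n_z=1$ show that $\bar d^1d^1=-d^1\bar d^1$ on $\HFK$. Since $\bar d^1$ vanishes in grading $g$, the composition above is zero. Therefore
$$\dim_\Lambda\HFK(g-1;\Lambda)\ge\rho_++\rho_-\ge\dim H=\dim\HFK(g).$$
Setting $t=1$ can only increase the dimension on the left.
\end{proof}

\section{Splitting off the handles}\label{Sect:Handles}

Throughout this section, $K$ is null-homologous and Floer simple, $X$ is irreducible, and $F$ is a minimal genus Seifert surface of genus $g\ge1$. Let $\varphi\in H^1(X)$ be dual to $F$.

\begin{prop}\label{prop:Handles}
After an isotopy of $F$, there are disjoint submanifolds $P_j\times S^1\subset\mathrm{int}(X)$, $j=1,\dots,g$, with incompressible boundary, such that $P_j$ is a one-holed torus and $F\cap(P_j\times S^1)=P_j\times\mathrm{pt}$.
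\end{prop}
\begin{proof}
By Lemma~\ref{lem:Graded}, $L$ is spanned by elements of the subspaces $H_\s\oplus H_{\s+\varepsilon}$. Since $L=\Delta\ne0$, we get $\varepsilon=0$ for every non-separating arc. These arcs generate $H_1(F,\partial F)\cong H_1(F)$. So the two pushoffs $H_1(F)\to H_1(N)$ agree. By the Mayer--Vietoris sequence, the map
$$r\co H_2(X;\Z)\to H_1(F;\Z),\qquad[G]\mapsto[G\cap F],$$
is onto.

By Theorem~\ref{thm:Tori}, $H_2(X)$ is generated by incompressible tori. Each is isotopic to a vertical torus in a component $V$ of the characteristic Seifert submanifold \cite{JS}. Let $A_V\subset H_1(F)$ be spanned by the images of the vertical tori in $V$. These subgroups generate $H_1(F)$ and are mutually orthogonal for the intersection form. That form is unimodular, so the sum is direct and each $A_V$ is unimodular.

Two vertical tori in $V$ meet in regular fibers. So the form on $A_V$ is divisible by the value of $\varphi$ on a regular fiber, and this value is $\pm1$ if $A_V\ne0$. In that case $V$ has no singular fibers and its base $O_V$ is orientable. Thus $V=O_V\times S^1$, and $A_V$ is $H_1(O_V)$ modulo the radical of its intersection form. The genera of these bases add up to $g$. Choose $g$ disjoint one-holed tori $P_j$ in them.

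Isotope $F$ to meet the tori $\partial P_j\times S^1$ minimally. Then $F\cap(P_j\times S^1)$ is essential, and it is not vertical, so we may assume it is horizontal \cite[Proposition~1.11]{Hatcher}. Each of its components covers $P_j$ and so has positive genus. As $F$ has genus $g$, there is exactly one component for each $j$. Its degree is $1$, so it is a section, and we choose the product structure accordingly.
\end{proof}

Remove the $P_j\times S^1$ from $X$ and the $P_j$ from $F$, to get $X_Q$ and a planar surface $Q\subset X_Q$. The boundary components of $Q$ are $\gamma_0=\partial F$ and $\gamma_j=\partial P_j$. Let $N_Q$ be the sutured manifold obtained by cutting $X_Q$ along $Q$. Then $N=N_Q\cup\bigcup_jP_j\times I$.

By Theorem~\ref{thm:Tori} and Lemma~\ref{lem:Replace}, $H_2(X_Q)$ is generated by tori. Give $X_Q$ two sutures on each boundary torus, with slope the meridian $\mu_0$ of $K$ or the fiber $\mu_j$ of $P_j\times S^1$. Decomposing along $Q$ gives $N_Q$. By Theorems~\ref{thm:Adj} and~\ref{thm:Juhasz},
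\begin{equation}\label{eq:c1}
c_1(\s)\text{ vanishes on }H_2(N_Q)\text{ for all $\s$ in the support of }N_Q.
\end{equation}

Choose a diagram $(S_Q,\ba,\bb)$ of $N_Q$, with complex $C_Q$ and homology $H_Q$. The same curves on $S=S_Q\cup\bigcup_jP_j$ give a diagram of $N$. After winding, both diagrams are admissible.

\begin{lem}\label{lem:Half}
We have $H_Q\ne0$. For each $i\ge1$, there is an arc pair in $S_Q$ from $\gamma_0$ to $\gamma_i$ whose two maps $H_*(E)\to H_Q$ are onto and have the same kernel.
\end{lem}
\begin{proof}
Let $u\subset Q$ be an arc from $\gamma_0$ to $\gamma_i$, let $u'$ be a parallel copy, and join them by a non-separating arc $\ell\subset P_i$. The union $\tau$ is non-separating in $F$. Choose arc pairs $(a,b)$ and $(a',b')$ in $S_Q$ representing $u$ and $u'$, with $a\cap a'=b\cap b'=\emptyset$. Let their ends be $q,r$ and $p,r'$, where $p,q\subset\gamma_0$. Join $a$ to $a'$ and $b$ to $b'$ by two copies of $\ell$ that cross once, at $v_*$. This gives a lift of $\tau$, for which $L=\Delta$ by Corollary~\ref{cor:Diag}.

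Choose non-separating closed curves $\delta_j\subset P_j$, with $\delta_i$ disjoint from $\ell$. We first check that $L=\Delta$ still holds after $S$ is cut along all the $\delta_j$. For any arc pair, let $E'=\ker\pi$. The long exact sequences give
\begin{align*}
\dim H_*(E')&=\dim H_*(E)+2\dim H-2\dim L,\\
\dim H_*(D)&=\dim H_*(E)+\dim H-2\dim L+2\dim(L\cap\Delta).
\end{align*}
So the condition $L=\Delta$ depends only on the dimensions of the homologies of $C$, $D$, $E$ and $E'$.

Each of these is the complex of an admissible sutured diagram. For $E$, close up the two arcs through separate bands. For $E'$, do the same after cutting the original band at $v_0$. In all four diagrams, $R_\pm$ is either $F$, or $F$ cut along $\tau$, possibly with a band attached. So the $\delta_j$ are homologically nontrivial there, and Lemma~\ref{lem:Cut} shows that the four dimensions are unchanged. In particular, $H_Q\cong H\ne0$.

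In the cut diagram, every $P_j$ is blocked except for the two triangles between the copies of $\ell$, and $v_*$ is a sink. Consider a nonnegative domain counted by $\partial_E$, $d_p$ or $d_q$. Its boundary cannot pass through $v_*$. So $E$ splits as
$$E=E_{\mathrm{mix}}\oplus\mathrm{Cone}\big(d_r+d_{r'}\co E_u\oplus E_{u'}\to C_Qv_*\big).$$
Here $E_u$ and $E_{u'}$ are the complexes of the pairs $(a,b)$ and $(a',b')$, while $E_{\mathrm{mix}}$ is spanned by the generators using $a$ and $b'$, or $a'$ and $b$.

Indeed, a domain that covers one of the triangles at $q,r,p,r'$ once has boundary along both arcs entering that triangle. It misses the other three triangles, so this boundary must end at the generator. Thus $d_r$ and $d_q$ are supported on $E_u$, where they are the two maps of the pair $(a,b)$. Likewise $d_{r'}$ and $d_p$ are supported on $E_{u'}$. Consequently
$$\Delta=L=\{(d_py',-d_qy)\mid y\in H_*(E_u),\ y'\in H_*(E_{u'}),\ d_ry+d_{r'}y'=0\}.$$
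It follows that $d_q\co H_*(E_u)\to H_Q$ is onto. Taking $y'=0$ shows that $\ker d_r\subset\ker d_q$. Comparing ranks, $d_r$ is onto as well, and the kernels are equal.
\end{proof}

\begin{prop}\label{prop:Classes}
For each $i\ge1$ there is a class $h_i\in H^1(N_Q)$ such that $h_i(\gamma_i)>0$, $h_i(\gamma_j)=0$ for $j\notin\{0,i\}$, and $h_i(\s-\s')=0$ for all $\s,\s'$ in the support of $N_Q$.
\end{prop}
\begin{proof}
Use the arc pair of Lemma~\ref{lem:Half}, and rename its ends $p$ and $q$. By Lemma~\ref{lem:Graded}, the map $\Theta=d_qd_p^{-1}$ gives isomorphisms $(H_Q)_\s\to(H_Q)_{\s+\varepsilon}$. The support is finite and nonempty, so $\varepsilon$ has finite order $n$.

Hence the diagram of Construction~\ref{constr:Pair} has a periodic domain $\mathcal P$ whose boundary contains each new curve $\pm n$ times. The part of $\mathcal P$ in $S_Q$ defines a class in $H_2(N_Q,\partial N_Q)$. Its boundary is $n$ times the loop formed by $a\subset R_-$ and $b\subset R_+$. That loop crosses $\gamma_0$ and $\gamma_i$ once each and misses the other sutures. So, with the appropriate sign, the dual class $h_i$ has the stated values on the $\gamma_j$.

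For a generator $\x$ of $C_Q$, let $\mu_\x$ be the Maslov index of $\mathcal P$ at $\x v_p$. This index is the evaluation of $c_1$ on the class of $\mathcal P$ \cite{Ju1}, so
\begin{equation}\label{eq:Maslov}
\mu_\x-\mu_{\x'}=\pm2h_i\big(\s(\x)-\s(\x')\big).
\end{equation}

Let $\s=\s(\x)$ lie in the support. Then so does every $\s+k\varepsilon$. By (\ref{eq:c1}), periodic domains of $(S_Q,\ba,\bb)$ have index zero in these Spin$^c$ structures. So the summands $(C_Q)_{\s+k\varepsilon}$ and $E_{\s+k\varepsilon}$ are relatively $\Z$--graded, and $d_p,d_q$ are homogeneous on them. Thus $\Theta^n$ is a homogeneous automorphism of $(H_Q)_\s$.

To find its degree, concatenate $n$ times a reversed domain through $p$, a domain through $q$, and the difference of the two bigons in the band. The result is a periodic domain that equals $\pm\mathcal P$ modulo periodic domains of $(S_Q,\ba,\bb)$. So the degree is $\pm\mu_\x$. A homogeneous automorphism of a nonzero finite-dimensional $\Z$--graded space has degree zero. Therefore $\mu_\x=0$ whenever $\s(\x)$ is in the support, and (\ref{eq:Maslov}) finishes the proof.
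\end{proof}

\section{The planar part}\label{Sect:Proof}

\begin{lem}\label{lem:Fiber}
Let $M$ be a connected irreducible manifold whose boundary consists of incompressible tori $T_0,\dots,T_g$, with $g\ge1$. Let $Q\subset M$ be a connected planar surface with one boundary component $\gamma_j$ on each $T_j$, and let $\varphi$ be its dual class. Assume that $\gamma_1,\dots,\gamma_g$ are independent in $H_1(M;\mathbb Q)$, and that $h\in H^1(M)$ is positive on each of them. If
$$\|m\varphi+h\|+\|m\varphi-h\|\le2m(g-1)$$
for some integer $m\ge1$, then $Q$ is a fiber of a fibration of $M$ over $S^1$.
\end{lem}
\begin{proof}
Take incompressible norm minimizing surfaces $F_\pm$ dual to $m\varphi\pm h$, with coherently oriented boundaries and no null-homologous components. Arrange that their boundaries meet minimally and that all circles of intersection are essential in both. Let $\Sigma$ be their oriented cut-and-paste sum. It has no sphere components, $-\chi(\Sigma)\le2m(g-1)$, and it meets $T_j$ in $2m$ coherent copies of $\gamma_j$.

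By the independence assumption, a component of $\Sigma$ with boundary has the same number $n$ of circles on every $T_j$. For such a component,
$$-\chi\ge n(g+1)-2\ge n(g-1),$$
with equality throughout only if it is planar and $n=1$. So there are exactly $2m$ components with boundary, and each is planar with one circle on each torus. An essential simple closed curve in such a component encloses a nonempty subset of $\gamma_1,\dots,\gamma_g$. Hence $h$ is nonzero on it. The same holds for $Q$, which is therefore incompressible.

Cut $M$ along $\Sigma$. Each arc or circle of $F_+\cap F_-$ gives a product disk or annulus in the resulting sutured manifold. Decomposing along all of these gives $M$ cut along $F_+\cup F_-$. On each piece $M'$ of the latter, both classes $m\varphi\pm h$ vanish, and so $h$ vanishes.

The boundary circles of the product annuli are homotopically nontrivial, and $h$ vanishes on them. So they do not lie on the planar components. Thus a component of $R_\pm(M')$ lying in a planar component is obtained by cutting along arcs only. It is $\pi_1$--injective there and $h$ vanishes on it, so it is a disk.

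Suppose that $R_-(M')$ contains such a disk. The adjacent suture meets $\partial M$, so the component of $R_+(M')$ across that suture also lies in a planar component, and is also a disk. Then $\partial M'$ contains a sphere. This sphere bounds a ball, which contains no component of $F_\pm$. So $M'$ is a product ball.

It follows that the region of $M-\Sigma$ on the positive side of a planar component is a union of product balls glued along product disks. This region is a product, and its other side is again a planar component. Continuing in this way we exhaust $M$. So $M$ fibers with fiber dual to $\varphi$, and the incompressible surface $Q$ is isotopic to the fiber \cite[Theorem~4]{Th}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
The listed knots are Floer simple by the K\"unneth formula. Conversely, let $K$ be null-homologous and Floer simple. Write $(Y,K)=(Y_0,K)\#(Y',U)$, where the exterior of $K$ in $Y_0$ is irreducible. By the K\"unneth formula and the fact that $\HF(Y')\ne0$, the knot is Floer simple in $Y_0$. So we may assume that $X$ is irreducible. If $K$ has genus $0$, then $Y=S^3$ and $K=B_0$. Assume that the genus $g$ is positive, and use the notation of Section~\ref{Sect:Handles}.

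We first show that $K$ is fibered. The group $H_1(Q)$ is generated by the $\gamma_j$, so the two pushoffs $H_1(Q)\to H_1(N_Q)$ agree. Hence the classes $h_i$ of Proposition~\ref{prop:Classes} extend over $X_Q$. This shows that $\gamma_1,\dots,\gamma_g$ are independent in $H_1(X_Q;\mathbb Q)$. Let $h=h_1+\cdots+h_g$, and orient the slopes so that $\varphi(\mu_j)=1$.

The two extreme faces of the support of $X_Q$ in the direction $\varphi$ come from decomposing along $Q$ and $-Q$. These decompositions give $N_Q$, and $N_Q$ with $R_\pm$ exchanged. The second has the diagram $(-S_Q,\bb,\ba)$, so its support is that of $N_Q$ with all differences negated. By Theorem~\ref{thm:Juhasz} and Proposition~\ref{prop:Classes}, $h$ is constant on each of the two faces.

For large $m$, the extreme values of $m\varphi\pm h$ on the support are attained on these faces. So
$$\mathrm{wd}(m\varphi+h)+\mathrm{wd}(m\varphi-h)=2m\,\mathrm{wd}(\varphi).$$
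Proposition~\ref{prop:Width} turns this into
$$\|m\varphi+h\|+\|m\varphi-h\|=2m\|\varphi\|\le2m(g-1).$$
By Lemma~\ref{lem:Fiber}, $N_Q$ is a product. Hence $N$ is a product, and $K$ is fibered with fiber $F$.

It remains to show that the monodromy $\psi$ is trivial. This is due to Hedden and Watson \cite{HW}, and we give a short proof valid over $\F$. Take $S=F$ with no curves, so that $H=\F$. Up to inverting $\psi$, a non-separating arc $\tau$ has the lift $(\tau,\psi(\tau))$. Put these arcs in minimal position relative to their ends. Then $E$ has zero differential, and its basis is the set of crossings.

In the universal cover, the two arcs starting at a given preimage of $p$ cross at most once. So $d_p$ is nonzero on at most one crossing, and then a bigon joins that crossing to $v_p$. The same holds for $q$. By Corollary~\ref{cor:Diag}, $d_p=-d_q\ne0$. So the two crossings coincide, and the two bigons give a homotopy from $\tau$ to $\psi(\tau)$ relative to the ends. Applying this to arcs that cut $F$ into a disk, we see that $\psi$ is isotopic to the identity relative to $\partial F$. Thus $K=B_g$.
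\end{proof}

\end{document}
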